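\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,bm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ts}{\mathsf{s}}
\newcommand{\tx}{\mathsf{x}}
\newcommand{\qu}{\mathsf{u}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\ones}{\bm{1}}
\newcommand{\ba}{\bar a}
\newcommand{\bPhi}{\bar\Phi}
\newcommand{\bA}{\bm{A}}
\newcommand{\bB}{\bm{B}}
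\newcommand{\bG}{\bm{G}}
\newcommand{\bO}{\bm{O}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bc}{\bm{c}}
\newcommand{\be}{\bm{e}}
\newcommand{\bo}{\bm{o}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bl}{\bm{\ell}}
\newcommand{\bz}{\bm{\zeta}}

\begin{document}

\title{Self-dual pivoting, Gaussian order statistics,\\ and the average speed of the simplex method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Dantzig's self-dual simplex method on a linear program with $m$ constraints, $n$ nonnegative variables, and independent Gaussian data. This is the average-case problem introduced by Smale in 1983. To our knowledge, no bound polynomial in both dimensions has been proved for it, although quadratic bounds are known for a lexicographic variant of the method. We prove that the expected number of pivots is of order $\min(m,n)^{3/2}$, uniformly in $m$ and $n$, and we determine the leading constant at every aspect ratio. The proof counts degenerate solutions of the optimality conditions by the Kac-Rice formula, and rewrites the resulting integral exactly as an average over the order statistics of two Gaussian samples.
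\end{abstract}

\section{Introduction and main results}

The simplex method runs far faster than its worst case suggests, and accounting for this is one of the oldest problems in the analysis of algorithms. Several pivoting schemes are now understood on random inputs. Most of them were designed with the analysis in mind, and much less is known about the classical ones.

Consider the linear program
\begin{equation}\label{eq:LP}
\text{minimize } \langle \bc,\bx\rangle \qquad \text{subject to}\qquad \bA\bx\le \bb,\quad \bx\ge \bm 0,
\end{equation}
where $\bA\in\R^{m\times n}$, $\bb\in\R^m$ and $\bc\in\R^n$. Dantzig's \emph{self-dual method} \cite{Dan63} replaces $(\bb,\bc)$ by $(\bb+t\ones,\bc+t\ones)$. When $t$ is large, $\bx=\bm 0$ is optimal. The method lowers $t$, and makes a primal or dual simplex pivot whenever the current basis stops being optimal. Either it reaches $t=0$ with a solution of \eqref{eq:LP}, or it stops earlier with a certificate that the primal or the dual is infeasible. No separate first phase is needed. The method is also Lemke's algorithm \cite{Lem65} for the optimality conditions of \eqref{eq:LP}, and it is a standard textbook form of the simplex method \cite{Van20}.

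Let $N$ be the number of pivots, that is, of changes of basis. Following Smale \cite{Sma83}, we take all entries of $\bA,\bb,\bc$ to be independent $\cN(0,1)$ variables, and we ask for the size of
\[
\rho(m,n)=\E[N].
\]
By duality, $\rho(m,n)=\rho(n,m)$. Smale proved that $\rho(m,n)\le c(m)(\log n)^{m(m+1)}$ for fixed $m$ and large $n$. Megiddo \cite{Meg86a} then bounded $\rho(m,n)$ by a function of $\min(m,n)$ alone. Neither result gives a polynomial bound when both dimensions grow.

Polynomial bounds were obtained soon afterwards by changing the algorithm. Adler and Megiddo \cite{AM85}, Todd \cite{Tod86}, and Adler, Karp and Shamir \cite{AKS87} proved a bound $O(\min(m,n)^2)$ for lexicographic variants, in which $\ones$ is in effect replaced by $(1,\varepsilon,\varepsilon^2,\dots)$ with $\varepsilon$ infinitesimal. A matching quadratic lower bound is proved in \cite{AM85}. These arguments count sign patterns, and they depend on the separation of scales in the starting vector. For the original method, the order of growth of $\rho(m,n)$ has to our knowledge remained open.

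We settle this problem by an approach that comes from spin glass theory. Fan, Mei and Montanari \cite{FMM21} located the critical points of the TAP free energy by counting them with the Kac-Rice formula. Conditionally on the equations, their Jacobian is a low-rank perturbation of a tractable random matrix. The rest of their integral can be compared with a product measure on the coordinates, and this localizes the count at the solution of a scalar fixed-point equation. We apply the same scheme to pivots, viewed as degenerate solutions of the optimality conditions.

\subsection{The expected number of pivots}

\begin{theorem}\label{thm:upper}
There is a universal constant $C$ such that, for all $m,n\ge 1$,
\[
\rho(m,n)\le C\min(m,n)^{3/2}.
\]
\end{theorem}

The proof is in Section \ref{sec:upper}. The main obstacle is one of precision. In \cite{FMM21}, the comparison with a product measure uses Sanov's theorem and loses a factor $e^{o(n)}$. Here the exponential growth rate is zero, so that factor contains the whole answer. We replace the large deviations step by an exact change of measure (Proposition \ref{prop:exact}). The primal and dual equations turn out to be coupled through a Mehler kernel. Integrating over $t$ turns this kernel into the Green function of the Ornstein-Uhlenbeck process, which factorizes. What remains is the joint law of the largest points of two independent Gaussian samples, multiplied by a weight of polynomial size.

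\subsection{The leading constant}\label{sec:constant}

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $\bPhi=1-\Phi$. For $u\ge0$, let $\xi_u$ have the law of $G-u$ given $G>u$, where $G\sim\cN(0,1)$. Set
\[
h(u)=\varphi(u)/\bPhi(u),\qquad \kappa(u)=(\E\,\xi_u^2)^{1/2},\qquad w(u)=\E\,\xi_u/\kappa(u).
\]
Integration by parts gives $\E\,\xi_u=h(u)-u$ and
\begin{equation}\label{eq:kappa}
\kappa(u)\,[\kappa(u)+u\,w(u)]=1.
\end{equation}
In particular, $\kappa(u)<1$ for $u>0$.

Given $u_1,u_2>0$ and $\theta\in(0,1)$, let $t>\max(u_1,u_2)$ be the unique solution of
\begin{equation}\label{eq:t}
a_1a_2=\theta,\qquad\text{where}\quad \ba_i=u_i/t,\quad a_i=(1-\ba_i^2)^{1/2}.
\end{equation}
(The left side increases from $0$ to $1$ with $t$.) Given also $\omega_1,\omega_2\in(0,1]$, define
\begin{equation}\label{eq:defs}
\begin{gathered}
\tau=1-\theta^2,\qquad \chi=a_1^2\ba_2^2+a_2^2\ba_1^2,\qquad \cJ=\frac{1}{t\,\ba_1\ba_2\,\chi},\qquad V_i=\ba_i^2+a_i^2u_i^2(1-\omega_i^2),\\
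\beta_0=\frac{a_1\ba_2^2u_1\omega_1-a_2\ba_1^2u_2\omega_2}{\tau},\qquad
\beta_1=\frac{a_2\ba_1(\theta u_1\omega_1+u_2\omega_2)}{\tau},\\
K_\star=\ba_1\,\big[\beta_0^2+V_1V_2\big]^{1/2}\,\big[\omega_1^2+(1-\omega_1^2)(\beta_1^2+V_2)\big]^{1/2}.
\end{gathered}
\end{equation}
Finally, let
\begin{equation}\label{eq:F}
F(u_1,u_2)=\ba_1\cJ K_\star\Big(\frac{1}{h(u_2)}+\frac{\kappa(u_2)}{a_1h(u_1)}\Big),\qquad\text{evaluated at}\quad \omega_i=w(u_i),\ \ \theta=\kappa(u_1)\kappa(u_2).
\end{equation}
When one argument is infinite we use the limiting values, which are computed in Section \ref{sec:limit}. With $h,\kappa,w$ evaluated at $u$, they are
\begin{equation}\label{eq:Finf}
F(u,\infty)=0,\qquad
F(\infty,u)=\Big(\frac1h+\frac1{\sqrt2}\Big)\big[1+\kappa^2(1-w^2)\big]^{1/2}\Big[\frac{1+\kappa^{-2}+u^2(1-w^2)}{2}\Big]^{1/2}.
\end{equation}
Write $\qu(z)=\bPhi^{-1}(z)$, with $\qu(0)=\infty$. For $\alpha\in[0,1]$, define
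\[
C_\star(\alpha)=\frac1\pi\int_0^{1/2}\sqrt z\,\Big[F\big(\qu(z),\qu(\alpha z)\big)+F\big(\qu(\alpha z),\qu(z)\big)\Big]\,\de z.
\]

\begin{theorem}\label{thm:limit}
The function $C_\star$ is finite, positive and continuous on $[0,1]$, and
\[
\lim_{m\to\infty}\ \sup_{n\ge m}\ \Big|\frac{\rho(m,n)}{m^{3/2}}-C_\star(m/n)\Big|=0.
\]
\end{theorem}

This theorem is proved in Section \ref{sec:limit}. It places no restriction on how fast $n$ grows with $m$.

\subsection{Consequences for Smale's problem}

\begin{corollary}\label{cor:order}
There are universal constants $c,C>0$ such that, for all $m,n\ge1$,
\[
c\min(m,n)^{3/2}\le\rho(m,n)\le C\min(m,n)^{3/2}.
\]
\end{corollary}

\begin{proof}
By the two theorems, it remains to bound $\rho$ below by a positive constant. With probability at least $3/4$, the smallest entry of $(\bb,\bc)$ is negative. If this entry is $b_i$, a first pivot occurs provided row $i$ of $\bA$ has a negative entry. If it is $c_j$, a first pivot occurs provided column $j$ has a positive entry. Hence $\rho(m,n)\ge3/8$.
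\end{proof}

Thus the average number of pivots is polynomial, but it is not linear. Comparing with the lower bound of \cite{AM85}, the traditional starting vector $\ones$ is faster than the lexicographic one by a factor of order $\min(m,n)^{1/2}$.

For square problems, $a_1=a_2=\kappa$, $\beta_0=0$, $\beta_1^2=1-\kappa^2$ and $V_1=V_2=uh\kappa^2$. The constant becomes
\[
C_\star(1)=\frac2\pi\int_0^\infty\varphi(u)\,\bPhi(u)^{1/2}\Big[\frac{w^2+(1-w^2)(1-\kappa^2+uh\kappa^2)}{1-\kappa^2}\Big]^{1/2}\de u .
\]
A rough quadrature, which plays no role in the proofs, gives $C_\star(1)\approx0.33$ and $C_\star(0)\approx0.16$.

\begin{remark}
In Lemke's formulation each change of basis takes two complementary pivots, so the step count there is $2N+O(1)$. Also, $N$ is unchanged if $\bA$, or the pair $(\bb,\bc)$, is multiplied by a positive scalar. The results therefore hold whenever $\bA$ and $(\bb,\bc)$ are independent, nonzero and spherically symmetric. They concern the mean of $N$. We do not prove that $N$ concentrates, and we do not treat other distributions.
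\end{remark}

\begin{remark}
Here is an informal reason for the exponent. When $m$, $n$ and the size $k$ of the basis are comparable, the optimal $\bx$ has norm of order one. Its derivative in $t$ is $\bB^{-1}\ones$ for a $k\times k$ submatrix $\bB$ of $\bA$, and this has norm of order $\sqrt k$. So each of order $k$ coordinates crosses its natural range about $\sqrt k$ times per unit of $t$.
\end{remark}

\subsection{Notations}

Throughout, $d=\min(m,n)$ and $[k]=\{1,\dots,k\}$. We write $\bA_{IJ}$ for the submatrix with rows $I$ and columns $J$, and $\|\cdot\|$ for the Euclidean norm. The letter $C$ denotes a universal constant that may change from line to line, and $X\asymp Y$ means $Y/C\le X\le CY$. We often use that $h(u)\asymp1+u$ for $u\ge0$. In the proofs, $m\le n$ is not assumed unless we say so.

\section{Related literature}

The probabilistic analysis of the simplex method is surveyed in \cite{Sha87}. Smale \cite{Sma83} expressed the average number of steps as a sum of Gaussian measures of polyhedral cones, and Megiddo \cite{Meg86a} estimated these measures with one dimension held fixed. Our Proposition \ref{prop:KR} is a reparametrization of the same sum. For a linear complementarity problem with an unstructured random matrix, the analogous sum grows exponentially \cite{Meg86b}, so the skew-symmetric structure of linear programming matters. Haimovich \cite{Hai83}, and independently Adler, obtained linear bounds for a parametric second phase in sign-invariant models. Those bounds leave out the cost of finding a feasible vertex. For complete simplex methods in the present model, the best bounds we know of are the quadratic ones in \cite{AM85,Tod86,AKS87}.

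Borgwardt \cite{Bor87} proved polynomial bounds for the shadow vertex method in a different model, with rotation-invariant constraints and a known feasible point. For Gaussian constraints, as their number tends to infinity in fixed dimension, his estimate of the shadow size already contains the power $3/2$ of the dimension. Smoothed analysis \cite{ST04,DH20,BH25} also studies the shadow vertex method, combined with a specially designed first phase. These works follow a moving objective over a fixed polyhedron. In the self-dual method the objective and the polyhedron move together.

The use of the Kac-Rice formula together with random matrix theory in high dimension goes back to \cite{Fyo04,ABC13}. The version we follow, for equations that are not rotation invariant, is that of \cite{FMM21}. There the Hessian has a diagonal part that depends on the point, and its determinant is bounded by free probability. Our Jacobian has no such part, so exact second moments are available. On the other hand, it is a product of two dependent determinants, and we need its mean up to a factor $1+o(1)$. Solutions of complementarity systems have been counted support by support, at the exponential scale, for bimatrix games \cite{MB05} and, with the methods of physics, for Lotka-Volterra equilibria \cite{RRBB23}. The product formula in Lemma \ref{lem:H}(a) is classical \cite{BS02}.

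\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

A \emph{basis of size $k$} is a pair $I\subseteq[m]$, $J\subseteq[n]$ with $|I|=|J|=k$. With $\bB=\bA_{IJ}$, it determines $\bx\in\R^J$ and $\by\in\R^I$ through
\begin{equation}\label{eq:basis}
\bB\bx-\bb_I=t\ones,\qquad -\bB^\sT\by-\bc_J=t\ones .
\end{equation}
Its \emph{basic variables} are the coordinates of $\bx$ and $\by$, together with the slacks and reduced costs
\[
s_i=b_i+t-\bA_{iJ}\bx\quad(i\notin I),\qquad r_j=c_j+t+\bA_{Ij}^\sT\by\quad(j\notin J).
\]
The basis is optimal at $t$ if all of these are nonnegative. A \emph{breakpoint} consists of a basis of size $k\ge1$ and a value $t>0$ at which the basis is optimal and one basic variable vanishes. It has type $\ts$ if that variable is a slack, and type $\tx$ if it is a coordinate of $\bx$. The other two types are mapped to these by the symmetry $(\bA,\bb,\bc)\mapsto(-\bA^\sT,\bc,\bb)$.

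For $\#\in\{\ts,\tx\}$, let $\Br_k^\#$ be the expected number of breakpoints of size $k$ and type $\#$. Statements about type $\tx$ always assume $k\ge2$. Set
\[
P(m,n)=\sum_{k=1}^d\Br_k^\ts+\sum_{k=2}^d\Br_k^\tx .
\]

\subsection{Kac-Rice formula}

For nonzero $\bx,\by\in[0,\infty)^k$ and $t>0$, introduce the order parameters
\begin{equation}\label{eq:order}
\begin{gathered}
a_1=\frac{\|\bx\|}{\sqrt{1+\|\bx\|^2}},\qquad a_2=\frac{\|\by\|}{\sqrt{1+\|\by\|^2}},\qquad \ba_i=\sqrt{1-a_i^2},\qquad u_i=t\ba_i,\qquad\theta=a_1a_2,\\
\be_1=\frac{\by}{\|\by\|},\qquad\be_2=\frac{\bx}{\|\bx\|},\qquad\omega_i=\frac{\langle\ones,\be_i\rangle}{\sqrt k},\qquad p_i=\sqrt k\,u_i\omega_i .
\end{gathered}
\end{equation}
The index $1$ refers to the row equations in \eqref{eq:basis}, and the index $2$ to the column equations. These definitions agree with \eqref{eq:t}, and we keep the notation \eqref{eq:defs}.

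Take $I=J=[k]$, and define
\[
D=\det\bB,\qquad D^\ts=\det\big[\bA_{[k+1],[k]},\ \ones\big],\qquad D^\tx=\det\big[\bA_{[k],[k-1]},\ \ones\big].
\]
For fixed $(\bx,\by,t)$, let $f(\bx,\by,t)$ be the density of the left sides of \eqref{eq:basis} at $(t\ones,t\ones)$. Let $\E_{\bx,\by,t}$ be the expectation conditional on \eqref{eq:basis}. For type $\ts$ we condition also on $s_{k+1}=0$. (If $k=m$, append an independent Gaussian row; the formula below is then zero.) The next statement is proved in Appendix \ref{app:KR}.

\begin{proposition}\label{prop:KR}
We have $|2\rho(m,n)-P(m,n)-P(n,m)|\le5$. Moreover,
\begin{align*}
\Br_k^\ts&=(m-k)\binom mk\binom nk\int\E_{\bx,\by,t}|DD^\ts|\ f(\bx,\by,t)\ \ba_1\varphi(u_1)\,\Phi(u_1)^{m-k-1}\Phi(u_2)^{n-k}\,\de\bx\,\de\by\,\de t,\\
\Br_k^\tx&=k\binom mk\binom nk\int\E_{\bx,\by,t}|DD^\tx|\ f(\bx,\by,t)\ \Phi(u_1)^{m-k}\Phi(u_2)^{n-k}\,\de\bx\,\de\by\,\de t .
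\end{align*}
Both integrals run over $\by\in(0,\infty)^k$ and $t>0$. The first runs over $\bx\in(0,\infty)^k$, and the second over $\bx\in(0,\infty)^{k-1}\times\{0\}$.
\end{proposition}

\subsection{Conditional Jacobian and density of the equations}

Normalize the conditional Jacobians by
\[
K^\ts=\frac{\E_{\bx,\by,t}|DD^\ts|}{k!\,\sqrt k},\qquad K^\tx=\frac{\E_{\bx,\by,t}|DD^\tx|}{k!}.
\]
We prove the following estimates in Section \ref{sec:det}.

\begin{proposition}\label{prop:det}
Let $\#\in\{\ts,\tx\}$.
\begin{enumerate}
\item[(a)] For all $k$ and all $(\bx,\by,t)$, we have $K^\#\le C\,\ba_1^2\,\ba_2\,\Lambda_0\Lambda_1$, where
\[
\Lambda_0=\frac{t\sqrt\chi}{\tau}+\frac1{\sqrt{k\tau}}+(1+a_1t)(1+a_2t),\qquad\Lambda_1=1+\beta_1+a_2u_2 .
\]
\item[(b)] Let $k\to\infty$ along a sequence of points $(\bx,\by,t)$ for which $a_i$, $a_iu_i$, $\omega_i$, $\beta_0$ and $\beta_1$ have finite limits, and $V_2$ has a positive limit. Then $K^\#-(2/\pi)K_\star\to0$.
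\end{enumerate}
\end{proposition}

The density is expressed through the Mehler kernel
\[
M_\theta(p_1,p_2)=\frac1{\sqrt{1-\theta^2}}\exp\Big\{-\frac{\theta^2(p_1^2+p_2^2)+2\theta p_1p_2}{2(1-\theta^2)}\Big\}.
\]

\begin{lemma}\label{lem:density}
We have $f(\bx,\by,t)=(\ba_1\ba_2)^k\,\varphi(u_1)^k\varphi(u_2)^k\,M_\theta(p_1,p_2)$.
\end{lemma}

\begin{proof}
The vectors $\ba_1(\bB\bx-\bb_I)$ and $-\ba_2(\bB^\sT\by+\bc_J)$ are standard Gaussian, with cross-covariance $-\theta\be_1\be_2^\sT$. We need their density at $(u_1\ones,u_2\ones)$. Only the components along $\be_1$ and $\be_2$ are correlated, and these take the values $p_1$ and $p_2$. The ratio of the bivariate normal density with correlation $-\theta$ to the product of its marginals is $M_\theta$.
\end{proof}

\subsection{Reduction to order statistics}

For $\nu>0$, define
\[
H_\nu(p)=\int_0^\infty r^{\nu-1}e^{-r^2/2-pr}\,\de r,\qquad R_\nu(p)=\frac{H_{\nu+1}(p)}{H_\nu(p)} .
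\]
The following properties are proved in Appendix \ref{app:H}.

\begin{lemma}\label{lem:H}
Let $\nu>0$ and $p,p_1,p_2\ge0$.
\begin{enumerate}
\item[(a)] $\displaystyle\Gamma(\nu)\int_0^1\theta^{\nu-1}M_\theta(p_1,p_2)\,\de\theta=H_\nu(p_1)H_\nu(p_2)$.
\item[(b)] With $R_\nu=R_\nu(p)$, we have $R_\nu(R_{\nu+1}+p)=\nu$, and
\[
\nu-1\le R_\nu(R_\nu+p)\le\nu,\qquad\frac{\nu}{\sqrt{\nu+1}+p}\le R_\nu\le\min\Big(\sqrt\nu,\frac\nu p\Big).
\]
\item[(c)] If $k\ge1$, $|\gamma|\le8$ and $k+\gamma\ge1/4$, then $H_{k+\gamma}(p)/H_k(p)\asymp\big(k/(\sqrt k+p)\big)^\gamma$.
\end{enumerate}
\end{lemma}

By part (a), the function
\[
\pi_\nu(\theta)=\frac{\Gamma(\nu)\,\theta^{\nu-1}M_\theta(p_1,p_2)}{H_\nu(p_1)H_\nu(p_2)}
\]
is a probability density on $(0,1)$. For each $k\le d$ and each type, we now sample the order parameters as follows.
\begin{enumerate}
\item Let $u_1$ and $u_2$ be the $k$-th largest points of two independent $\cN(0,1)$ samples, of sizes $m$ and $n$. The remaining steps are carried out only if $u_1,u_2>0$.
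\item Let $\bm\xi_1,\bm\xi_2\in\R^k$ have independent coordinates, distributed as $\xi_{u_1}$ and $\xi_{u_2}$ respectively. For type $\tx$, set the last coordinate of $\bm\xi_2$ to zero. Put $\be_i=\bm\xi_i/\|\bm\xi_i\|$. This determines $\omega_i$ and $p_i$.
\item Draw $\theta$ from $\pi_k$. By \eqref{eq:t} and \eqref{eq:order}, this determines $(\bx,\by,t)$.
\end{enumerate}
Define
\[
\lambda=\frac{(m-k)\bPhi(u_1)}{k\,\Phi(u_1)},\qquad\eta=\frac{R_{k-1}(p_2)}{\sqrt k},
\]
\begin{equation}\label{eq:W}
W_k^\ts=\frac{\lambda}{h(u_2)}\,\ba_1\cJ K^\ts,\qquad W_k^\tx=\frac{\eta}{a_1h(u_1)}\,\ba_1\cJ K^\tx .
\end{equation}
The weights, and all other quantities that require $u_1,u_2>0$, are set to zero when this condition fails. We use the same convention for $\lambda$.

\begin{proposition}\label{prop:exact}
For both types, $\Br_k^\#=\sqrt k\;\E[W_k^\#]$.
\end{proposition}

\begin{proof}
By \eqref{eq:t}, the map $(\|\bx\|,\|\by\|,t)\mapsto(u_1,u_2,\theta)$ is a bijection from $(0,\infty)^3$ to $(0,\infty)^2\times(0,1)$. In logarithmic coordinates on both sides, its Jacobian is
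\[
\det\begin{pmatrix}-a_1^2&0&1\\0&-a_2^2&1\\\ba_1^2&\ba_2^2&0\end{pmatrix}=\chi .
\]
Since $t/(u_1u_2\chi)=\cJ$, this gives
\[
\frac{\de\|\bx\|}{\|\bx\|}\,\frac{\de\|\by\|}{\|\by\|}\,\de t=\cJ\,\de u_1\,\de u_2\,\frac{\de\theta}{\theta}.
\]
Write $\bx$ and $\by$ in polar coordinates, with surface measures $\de\be_i$, and note that $\ba_1\ba_2\|\bx\|\|\by\|=\theta$. For type $\ts$, Lemma \ref{lem:density} yields
\begin{equation}\label{eq:measure}
f\,\de\bx\,\de\by\,\de t=\frac{\cJ}{(k-1)!}\ \pi_k(\theta)\,\de\theta\ \prod_{i=1,2}\varphi(u_i)^kH_k(p_i)\,\de u_i\,\de\be_i .
\end{equation}
For type $\tx$ the vector $\bx$ has one dimension fewer, so there is an extra factor $1/\|\bx\|=\ba_1/a_1$.

In the sampling scheme, $u_1$ has density $k\binom mk\Phi^{m-k}\bPhi^{k-1}\varphi$. Given $u_1$, the vector $\bm\xi_1$ has density $h(u_1)^k\exp\{-\|\bm\xi\|^2/2-u_1\langle\ones,\bm\xi\rangle\}$ on the positive orthant. Therefore $(u_1,\be_1)$ has density
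\[
k\,h(u_1)\binom mk\Phi(u_1)^{m-k}\varphi(u_1)^kH_k(p_1).
\]
For type $\ts$, the density of $(u_2,\be_2)$ has the same form with $n$ in place of $m$. For type $\tx$, it is
\[
k\binom nk\Phi(u_2)^{n-k}\varphi(u_2)^kH_{k-1}(p_2).
\]
Insert \eqref{eq:measure} into Proposition \ref{prop:KR} and divide by these densities. The factors that remain are
\[
\frac{(m-k)\,\ba_1\varphi(u_1)}{\Phi(u_1)}\cdot\frac{\cJ}{(k-1)!}\cdot\frac{k!\sqrt k\,K^\ts}{k^2h(u_1)h(u_2)}
\qquad\text{and}\qquad
\frac{\ba_1}{a_1}\cdot\frac{\cJ}{(k-1)!}\cdot\frac{R_{k-1}(p_2)\,k!\,K^\tx}{k\,h(u_1)} .
\]
They equal $\sqrt k\,W_k^\ts$ and $\sqrt k\,W_k^\tx$.
\end{proof}

The weights are singular near $u_1=u_2=0$. In addition, one of the two thresholds may be arbitrarily large compared with $d$. The next bound, proved in Section \ref{sec:moments}, controls both effects. On $\{u_1,u_2>0\}$, let
\[
\delta=\min\Big(1,\sqrt{u_1^2+u_2^2}\Big),\qquad Z=1+\min(u_1,u_2)+\lambda .
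\]

\begin{proposition}\label{prop:moments}
For both types,
\begin{align}
\E[W_k^\#\mid u_1,u_2]&\le CZ^C\big(\delta^{-1/2}+k^{-1/2}\delta^{-1}\big)&&\text{if }k\ge2,\label{eq:first}\\
\E[(W_k^\#)^2\mid u_1,u_2]&\le CZ^C\delta^{-2}&&\text{if }k\ge4.\label{eq:second}
\end{align}
For $W_1^\ts$, the bound \eqref{eq:first} holds with the additional factor $1+|u_1-u_2|^{-1/4}$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:upper}}

All expectations in this proof are restricted to $\{u_1,u_2>0\}$. Let $u_\circ$ be the threshold that comes from a sample of size $d$.

The variable $\bPhi(u_1)$ has the $\mathrm{Beta}(k,m-k+1)$ law, and $\lambda\le2m\bPhi(u_1)/k$. Hence each moment of $\lambda$ is bounded uniformly in $k$ and $m$. Since $u_\circ$ is at most the maximum of $d$ Gaussians, each moment of $Z$ is bounded by a constant times a power of $\log(2d)$.

On $(0,1)$, the density of $u_1$ equals
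\[
k\,h(u)\,\P\big(\mathrm{Bin}(m,\bPhi(u))=k\big)\le Ck/\sqrt m\le C\sqrt k .
\]
The same bound holds for $u_2$. Splitting at $u_i=k^{-1/2}$ gives $\E[\min(1,u_i)^{-3/4};u_i>0]\le Ck^{3/8}$. Now $\delta^2\ge\min(1,u_1)\min(1,u_2)$, so by independence
\begin{equation}\label{eq:delta}
\E[\delta^{-3/2}]\le Ck^{3/4}.
\end{equation}

Let $k\ge2$. Apply the inequality $XY\le X^3+Y^{3/2}$ in \eqref{eq:first}. Using \eqref{eq:delta} and $\delta\ge\min(1,u_\circ)$, we get
\[
\E[W_k^\#]\le C\big(1+\E\,\psi(u_\circ)\big),\qquad\psi(u)=(u^C+u^{-3/4})\,\mathbf 1\{u>0\}.
\]
As $k$ runs through $[d]$, the threshold $u_\circ$ runs through all the order statistics of its sample. Hence the sum over $k$ of $\E\,\psi(u_\circ)^{5/4}$ is at most $d\int\psi^{5/4}\varphi\le Cd$. By Jensen's inequality,
\begin{equation}\label{eq:UI}
\frac1d\sum_{k=2}^d\big(\E[W_k^\#]\big)^{5/4}\le C .
\end{equation}

Let $k=1$. The density of $u_\circ$ is at most $d$, so $\E|u_1-u_2|^{-7/8}\le Cd$. Apply H\"older's inequality to the three factors $Z^C$, $\delta^{-1}$ and $1+|u_1-u_2|^{-1/4}$, with exponents $21$, $3/2$ and $7/2$. This gives
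\begin{equation}\label{eq:k1}
\E[W_1^\ts]\le Cd^{2/7}\log^C(2d)\le Cd .
\end{equation}
By Proposition \ref{prop:exact}, the bounds \eqref{eq:UI} and \eqref{eq:k1} imply $P(m,n)\le Cd^{3/2}$. The same holds for $P(n,m)$, and Proposition \ref{prop:KR} completes the proof.\qed

\section{Proof of Proposition \ref{prop:det}}\label{sec:det}

Choose an orthonormal basis of $\R^I$ that begins with $\be_1$, and one of $\R^J$ that begins with $\be_2$. In these bases $\ones=(\sqrt k\,\omega_i,\bo_i)$, where $\bo_i\in\R^{k-1}$ and $\|\bo_i\|^2=k(1-\omega_i^2)$. Write
\[
\bB=\begin{pmatrix}\beta&-\bv_2^\sT\\\bv_1&\bG\end{pmatrix}.
\]

\begin{lemma}\label{lem:cond}
Conditionally on \eqref{eq:basis}, the four blocks are independent, $\bG$ has independent $\cN(0,1)$ entries, and
\[
\bv_i=a_iu_i\bo_i+\ba_i\bz_i,\quad\bz_i\sim\cN(0,\mathbf I_{k-1}),\qquad\beta\sim\cN\big(\sqrt k\,\beta_0,\ \ba_1^2\ba_2^2/\tau\big).
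\]
The variable $\beta'=(\beta-a_1p_1)/\ba_1$ has mean $-\sqrt k\,\beta_1$ and variance at most $1$. For type $\ts$, row $k+1$ of $\bA$ restricted to $J$ is independent of $\bB$. It has the form $(a_1u_1+\ba_1\zeta_0,\bl^\sT)$, where $(\zeta_0,\bl)$ is standard Gaussian.
\end{lemma}

\begin{proof}
The conditions read $a_1\bB\be_2-\ba_1\bb_I=u_1\ones$ and $-a_2\bB^\sT\be_1-\ba_2\bc_J=u_2\ones$. They do not involve $\bG$. Each $\bv_i$ is observed once, through $a_i\bv_i+\ba_i\cdot(\text{independent standard noise})=u_i\bo_i$. This gives its conditional law, and the extra row is treated in the same way.

The entry $\beta$ is observed twice. Its conditional precision is $1+a_1^2/\ba_1^2+a_2^2/\ba_2^2=\tau/(\ba_1\ba_2)^2$, and its conditional mean is $a_1p_1/\ba_1^2-a_2p_2/\ba_2^2$ divided by this precision. The claims about $\beta'$ follow from $\tau-\ba_2^2=a_2^2\ba_1^2$.
\end{proof}

Up to sign, $D^\#$ is the determinant of $[\bB,\ones]$ with one row added. For type $\ts$ the added row is $(\bA_{k+1,J},1)$. For type $\tx$ it is the $k$-th coordinate vector followed by $0$. In the latter case $x_k=0$, so this coordinate vector has the form $(0,\bl)$ in our basis, with $\|\bl\|=1$ and $\langle\bl,\bo_2\rangle=1$. Move the last column to the second position, and subtract $a_1u_1$ times it from the first. We obtain
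\begin{equation}\label{eq:Dsharp}
\pm D^\#=\ba_1\det\begin{pmatrix}\beta'&\sqrt k\,\omega_1&-\bv_2^\sT\\\epsilon\zeta_0&\epsilon&\bl^\sT\\\bz_1&\bo_1&\bG\end{pmatrix}=D'+\epsilon D'',
\end{equation}
where $\epsilon=1$ for type $\ts$ and $\epsilon=0$ for type $\tx$. Here $D'$ and $D''$ denote the same expression with the middle row replaced by $(0,0,\bl^\sT)$ and $(\zeta_0,1,\bm0)$, respectively.

\subsection{Proof of part (a)}

For a deterministic $(k-1)\times(k-1)$ matrix $\bm L$,
\[
\E\det(\bG+\bm L)^2=\sum_{j=0}^{k-1}(k-1-j)!\ \mathsf e_j(\bm L),
\]
where $\mathsf e_j(\bm L)$ is the $j$-th elementary symmetric function of the squared singular values. Indeed, by orthogonal invariance we may take $\bm L$ diagonal. The determinant then expands in principal minors of $\bG$. These are orthogonal in $L^2$, and a minor of size $l$ has second moment $l!$.

Let $\bm E$ be $2\times2$, and let $\bm X,\bm Y$ be $(k-1)\times2$. Taking a Schur complement, and using continuity when $\bm E$ is singular, we get
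\begin{equation}\label{eq:border}
\begin{aligned}
\E\det\begin{pmatrix}\bm E&\bm Y^\sT\\\bm X&\bG\end{pmatrix}^2
={}&(k-1)!\,(\det\bm E)^2+(k-2)!\,\|\bm X\adj(\bm E)\bm Y^\sT\|_F^2\\
&+(k-3)!\,\det(\bm X^\sT\bm X)\det(\bm Y^\sT\bm Y).
\end{aligned}
\end{equation}
Terms with a negative factorial are omitted. In the same way, the average of $D^2$ over $\bG$ is $(k-1)!\,\beta^2+(k-2)!\,\|\bv_1\|^2\|\bv_2\|^2$.

Since $u_i=t\ba_i$, we have $\E\|\bv_i\|^2\le k\ba_i^2(1+a_i^2t^2)$ and $|\beta_0|\le t\ba_1\ba_2\sqrt\chi/\tau$. Therefore
\begin{equation}\label{eq:D2}
\E D^2\le Ck!\,(\ba_1\ba_2\Lambda_0)^2 .
\end{equation}
Averaging over $\bG$ with \eqref{eq:border} also gives
\begin{align*}
\E_{\bG}(D'/\ba_1)^2&\le\|\bl\|^2\Big[(k-2)!\,\|\beta'\bo_1-\sqrt k\,\omega_1\bz_1\|^2+(k-3)!\,\|\bz_1\|^2\|\bo_1\|^2\|\bv_2\|^2\Big],\\
\E_{\bG}(D''/\ba_1)^2&=(k-1)!\,(\beta'-\sqrt k\,\omega_1\zeta_0)^2+(k-2)!\,\|\bz_1-\zeta_0\bo_1\|^2\|\bv_2\|^2 .
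\end{align*}
Both $\E\beta'^2$ and $\E\|\bv_2\|^2$ are at most $k\Lambda_1^2$. By independence,
\begin{equation}\label{eq:Dprime}
\E D'^2\le Ck!\,(\ba_1\Lambda_1)^2\,\E\|\bl\|^2,\qquad\E D''^2\le Ck!\,(\ba_1\Lambda_1)^2 .
\end{equation}
We have $\E\|\bl\|^2=k-1$ for type $\ts$ and $\|\bl\|=1$ for type $\tx$. Part (a) now follows from the Cauchy-Schwarz inequality.\qed

\subsection{Proof of part (b)}

By \eqref{eq:Dprime}, and because $\E D^2=O(k!)$ along the sequence, the term $D''$ contributes $O(k^{-1/2})$ to $K^\ts$. For type $\ts$, the norm of $\bl$ is independent of its direction and has mean $(1+o(1))\sqrt k$. So in both cases it suffices to find the limit of $\E|DD'|/k!$ when $\bl$ is a unit vector. In both cases, $\langle\bl,\bv_2\rangle/\sqrt k\to0$ in probability. In the rest of the proof, the parameters denote their limits.

Condition on everything except $\bG$. Rotate the last $k-1$ rows so that $\bo_1$ points along the first axis and $\bz_1$ lies in the plane of the first two axes, with nonnegative second coordinate. As vectors in this plane,
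\[
\bo_1/\sqrt k\to\big(\sqrt{1-\omega_1^2},\,0\big),\qquad\bz_1/\sqrt k\to(0,1)
\]
in probability, and $\bv_1$ lies in the same plane.

Let $\cV$ be the volume spanned by the remaining $k-3$ rows of $\bG$, so that $\E\cV^2=(k-1)!/2$. Let $\bO\in\R^{(k-1)\times2}$ be a uniformly chosen orthonormal frame of their kernel. Then $\bO$ is uniform among all $2$-frames. The first two rows of $\bG$, multiplied by $\bO$, form a standard Gaussian matrix $\bG_2$, and $\cV,\bO,\bG_2$ are independent. We have
\[
|D|=\cV\,\Big|\det\begin{pmatrix}\beta&-\bv_2^\sT\bO\\\bv_1&\bG_2\end{pmatrix}\Big|,\qquad
|D'|=\cV\,\ba_1\,\Bigg|\det\begin{pmatrix}\beta'&\sqrt k\,\omega_1&-\bv_2^\sT\bO\\0&0&\bl^\sT\bO\\\bz_1&\bo_1&\bG_2\end{pmatrix}\Bigg| .
\]
The vectors $\bO^\sT\bv_2/\sqrt{V_2}$ and $\sqrt k\,\bO^\sT\bl$ converge in law to independent standard Gaussian vectors in $\R^2$. Define three vectors in $\R^3$ by
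\[
\bm q=\big(\omega_1/\sqrt{V_2},\ \sqrt{1-\omega_1^2},\ 0\big),\qquad\bm q'=\big(-\beta_1/\sqrt{V_2},\ 0,\ 1\big),\qquad\bm p=a_1u_1\bm q+\ba_1\bm q' .
\]
Then $\bm p$ is the limit of $(\beta/\sqrt{V_2},\bv_1)/\sqrt k$. Dividing the first row of each determinant by $\sqrt{V_2}$, we find that
\begin{equation}\label{eq:weak}
\frac{|DD'|}{k\cV^2}\ \Longrightarrow\ V_2\,\big|\det[\bm p,\bm\Gamma]\big|\,\big|\det[\bm p,\bm q,\bm\Gamma\bm g]\big| ,
\end{equation}
where $\bm\Gamma\in\R^{3\times2}$ and $\bm g\in\R^2$ are independent and standard Gaussian. The left side is independent of $\cV$. All its moments are bounded, so its mean converges as well.

To compute the mean of the right side, rotate $\bm g$ onto the first axis, and project the columns of $\bm\Gamma$ onto the plane $\bm p^\perp$. Let $\bm g'$ be the projection of the first column. The two determinants then have absolute values
\[
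\|\bm p\|\,\|\bm g'\|\,|G|\qquad\text{and}\qquad\|\bm g\|\,\|\bm p\times\bm q\|\,\|\bm g'\|\,|\sin\vartheta| .
\]
Here $G\sim\cN(0,1)$, the angle $\vartheta$ is uniform, and $\|\bm g\|,\|\bm g'\|,G,\vartheta$ are independent. We have $\E\|\bm g\|\,\E|G|=1$, $\E\|\bm g'\|^2=2$ and $\E|\sin\vartheta|=2/\pi$. Since $k\,\E\cV^2=k!/2$, it follows that
\[
\E|DD'|/k!\to(2/\pi)\,V_2\,\|\bm p\|\,\|\bm p\times\bm q\| .
\]
Finally, $V_2\|\bm p\|^2=\beta_0^2+V_1V_2$, and
\[
V_2\|\bm p\times\bm q\|^2=\ba_1^2V_2\|\bm q'\times\bm q\|^2=\ba_1^2\big[\omega_1^2+(1-\omega_1^2)(\beta_1^2+V_2)\big].
\]
The limit is therefore $(2/\pi)K_\star$.\qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

We use one elementary estimate here and in Section \ref{sec:moments}. For every $u\ge0$, the density of $(1+u)\xi_u$ at $v>0$ satisfies
\begin{equation}\label{eq:excess}
\frac{h(u)}{1+u}\exp\Big\{-\frac{uv}{1+u}-\frac{v^2}{2(1+u)^2}\Big\}\le Ce^{-v/2}.
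\end{equation}
To see this, treat $u\ge1$ and $u<1$ separately. As $u\to\infty$, the density tends to $e^{-v}$. Hence
\begin{equation}\label{eq:tail}
h(u)/u\to1,\qquad u\,\kappa(u)\to\sqrt2,\qquad w(u)\to1/\sqrt2 .
\end{equation}

\subsection{Localization of the order parameters}

\begin{proposition}\label{prop:local}
Suppose that $d\to\infty$, $k/m\to z_1$ and $k/n\to z_2$, where $0<\max(z_1,z_2)<1/2$. Then, for both types,\[
u_i\to\qu(z_i),\qquad\lambda\to1,\qquad\frac{\omega_i}{w(u_i)}\to1,\qquad\frac{\theta}{\kappa(u_1)\kappa(u_2)}\to1,\qquad\frac{\eta}{\kappa(u_2)}\to1
\]
in probability. One of the two limits $\qu(z_i)$ may be infinite.
\end{proposition}

\begin{proof}
Since $k\to\infty$, the Beta laws give $m\bPhi(u_1)/k\to1$ and $n\bPhi(u_2)/k\to1$. This proves the first two claims. By \eqref{eq:excess}, the law of large numbers for the coordinates of $(1+u_i)\bm\xi_i$ and for their squares holds uniformly in $u_i$. Their means are bounded away from zero, and the third claim follows.

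Let $\nu\in\{k-1,k,k+1\}$ and $X=R_\nu(p_i)/\sqrt k$. By Lemma \ref{lem:H}(b), $X(X+u_i\omega_i)=1+O(1/k)$. Comparing with \eqref{eq:kappa} shows that $X/\kappa(u_i)\to1$, whatever the size of $u_i$. This proves the claim about $\eta$. By Lemma \ref{lem:H}(a), the first two moments of $\pi_k$ are
\[
\frac{R_k(p_1)R_k(p_2)}{k}\qquad\text{and}\qquad\frac{R_k(p_1)R_k(p_2)}{k}\cdot\frac{R_{k+1}(p_1)R_{k+1}(p_2)}{k+1}.
\]
The claim about $\theta$ follows from Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Suppose that $d\to\infty$, $k/m\to z_1$ and $k/n\to z_2$, and let $z=\max(z_1,z_2)$. Then $\E[W_k^\ts]+\E[W_k^\tx]$ tends to $(2/\pi)F(\qu(z_1),\qu(z_2))$ if $0<z<1/2$, and to zero if $z>1/2$.
\end{lemma}

\begin{proof}
Suppose that an event determined by $(u_1,u_2)$ has probability exponentially small in $d$. By \eqref{eq:first}, \eqref{eq:delta} and H\"older's inequality, it contributes $o(1)$ to $\E[W_k^\#]$. If $z>1/2$, then $\{u_\circ>0\}$ is such an event, and we are done.

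If $0<z<1/2$, we may in the same way discard the event $\{u_\circ<\qu(z)/2\}$. On its complement, $\delta$ is bounded away from zero. The moments of $Z$ are bounded too, because $\E(u_\circ)_+^j\le(d/k)\,\E|G|^j$. By \eqref{eq:second}, the weights are then bounded in $L^2$. It remains to identify their limits in probability.

If $z_1,z_2>0$, all the quantities in \eqref{eq:t} and \eqref{eq:defs} are continuous at the limit point of Proposition \ref{prop:local}, and $V_2>0$ there. Proposition \ref{prop:det}(b) applies. The limits of the two weights \eqref{eq:W} are $2/\pi$ times the two terms of \eqref{eq:F}.

Suppose that $z_1=0$, and evaluate $h,\kappa,w$ at $u=\qu(z_2)$. Then $u_1\to\infty$, so $\ba_2\le u_2/u_1\to0$ and $a_1/\theta\to1$. By \eqref{eq:tail} and \eqref{eq:kappa},
\begin{gather*}
t/u_1\to1,\qquad\ba_1\to1,\qquad\chi\to1,\qquad\cJ\to1/u,\qquad a_1u_1\to\sqrt2\,\kappa,\qquad\omega_1^2\to1/2,\\
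V_1\to1+\kappa^2,\qquad V_2\to u^2(1-w^2)>0,\qquad\beta_0\to-uw,\qquad\beta_1\to\kappa+uw=1/\kappa .
\end{gather*}
Also $\eta/(a_1h(u_1))\to1/\sqrt2$. Proposition \ref{prop:det}(b) applies again, and gives the value $F(\infty,u)$ in \eqref{eq:Finf}.

If $z_2=0$, the same computation applies with the indices exchanged. The quantities $\cJ$, $V_i$ and $\beta_0$ have finite limits, the limit of $V_2$ is positive, $a_1\to1$, and $\beta_1\to0$. Now $\ba_1\to0$, so both weights tend to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

Consider any sequence with $m\le n$, $m\to\infty$ and $m/n\to\alpha\in[0,1]$. Write $k(z)=\lceil zm\rceil$. By Proposition \ref{prop:exact} and \eqref{eq:k1},
\[
\frac{P(m,n)}{m^{3/2}}=\int_{1/m}^1\sqrt{\frac{k(z)}m}\ \Big(\E[W^\ts_{k(z)}]+\E[W^\tx_{k(z)}]\Big)\,\de z+O(m^{-1/2}).
\]
The integrand is bounded in $L^{5/4}$ by \eqref{eq:UI}, and it converges for each $z\ne1/2$ by Lemma \ref{lem:pointwise}. Its limit is therefore integrable, and
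\[
\frac{P(m,n)}{m^{3/2}}\to\frac2\pi\int_0^{1/2}\sqrt z\,F\big(\qu(z),\qu(\alpha z)\big)\,\de z .
\]
The same argument applies to $P(n,m)$, with the arguments of $F$ exchanged. Proposition \ref{prop:KR} now gives $\rho(m,n)/m^{3/2}\to C_\star(\alpha)<\infty$.

This holds along every such sequence. If $\alpha_j\to\alpha$, choose $m_j\ge j$ and $n_j\ge m_j$ so that $m_j/n_j$ is within $1/j$ of $\alpha_j$, and $\rho(m_j,n_j)/m_j^{3/2}$ is within $1/j$ of $C_\star(\alpha_j)$. This shows that $C_\star(\alpha_j)\to C_\star(\alpha)$. Uniformity in $n$ follows from this continuity and the compactness of $[0,1]$. Finally, $F(u_1,u_2)>0$ whenever $u_2<\infty$, so $C_\star>0$.\qed

\section{Proof of Proposition \ref{prop:moments}}\label{sec:moments}

Fix $u_1,u_2>0$, and write
\begin{gather*}
\|u\|=\sqrt{u_1^2+u_2^2},\qquad L_i=1+u_i,\qquad\hat\theta=\theta L_1L_2,\qquad T=\min(L_1,L_2)+\hat\theta,\\
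\Omega=\omega_1\omega_2,\qquad\Upsilon=\frac{\sqrt\delta}{\tau}+\frac{\sqrt\tau+k^{-1/2}}{\delta}.
\end{gather*}
Considering $\tau\le\delta$ and $\tau>\delta$ separately shows that $\Upsilon\ge\tau^{-1/2}\ge1$.

\medskip\noindent
{\bf Step 1. Bound the weights pointwise.}
Lemma \ref{lem:H}(b) gives $\eta\le\min(1,1/(u_2\omega_2))\le2/(\omega_2L_2)$. Together with Proposition \ref{prop:det}(a), this yields
\begin{equation}\label{eq:Psi}
W_k^\ts\le C\lambda\Psi,\qquad W_k^\tx\le\frac{C\,\Psi}{\omega_2\,a_1L_1L_2},\qquad\text{where}\quad\Psi=\frac{\ba_1^2\Lambda_0\Lambda_1}{t\chi}.
\end{equation}
Let $a=\max(a_1,a_2)$. From $\max_i\ba_i^2\le\tau\le\ba_1^2+\ba_2^2$ and $\tau=\chi+\ba_1^2\ba_2^2$, we get
\begin{equation}\label{eq:elem}
t^2\tau\le\|u\|^2\le2t^2\tau,\qquad a^2\tau/2\le\chi\le\tau,\qquad\Lambda_1\le1+3a_2t .
\end{equation}
We distinguish two cases.

\emph{Case 1: $\theta\le1/2$, and $u_j\ge2L_i$ for some ordering $\{i,j\}=\{1,2\}$.} Then $\ba_i\le1/2$ and $a_j=\theta/a_i\le2\theta/\sqrt3$. It follows that
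\[
\tau\ge\chi\ge1/2,\qquad2\le t\le2u_j,\qquad a_jt\le C\hat\theta .
\]
Hence $\Lambda_0\le CtT$. If $j=2$, then $\Lambda_1\le CT$ by \eqref{eq:elem}. If $j=1$, then $\Lambda_1\le C(1+\theta u_1+u_2)\le CT$ by the definition of $\beta_1$. Thus $\Psi\le CT^2$.

\emph{Case 2: all other parameters.} Now $\max(L_1,L_2)\le3T$, so $\delta\le\|u\|\le CT\delta$. By \eqref{eq:elem},
\[
\Psi\le\frac C{a^2}\,(1+t)\Big[\frac1{\sqrt\tau}+\frac1{t\sqrt{k\tau}}+\frac1t+t\Big],\qquad\frac{\delta}{2\sqrt\tau}\le t\le\frac{CT\delta}{\sqrt\tau}.
\]
On expanding the product, each of the eight terms is at most $CT^2$ times one of the quantities $\tau^{-1/2}$, $\delta/\tau$, $\sqrt\tau/\delta$ and $k^{-1/2}/\delta$. Thus $\Psi\le CT^2\Upsilon/a^2$.

We have $a_1\ge\theta$, $a^2\ge\theta$ and $a_1a^2\ge\theta^{3/2}$. In Case 2 we also have $L_1L_2\le9T^2$. So in both cases \eqref{eq:Psi} gives
\begin{equation}\label{eq:Wbound}
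W_k^\#\le C(\lambda+\omega_2^{-1})\,T^4\,(1+\hat\theta^{-3/2})\,\Upsilon .
\end{equation}

When $k=1$, the factor $\hat\theta^{-3/2}$ is not integrable, and we refine Case 2. If $\theta>1/2$, then $a^{-2}\le2$. If $\theta\le1/2$, then $t\le2\|u\|$, and
\[
a^2\ge|a_1^2-a_2^2|=\frac{|u_1^2-u_2^2|}{t^2}\ge\frac{|u_1-u_2|}{CT}.
\]
Combined with $a^2\ge\theta$, this gives $a^{-2}\le CT^2\hat\theta^{-3/4}|u_1-u_2|^{-1/4}$. Hence \eqref{eq:Wbound} holds for $W_1^\ts$ with $\hat\theta^{-3/2}$ replaced by $\hat\theta^{-3/4}|u_1-u_2|^{-1/4}$.

\medskip\noindent
{\bf Step 2. Average over $\theta$.}
Fix $\be_1$ and $\be_2$, and let $\E_\nu$ denote the expectation under $\pi_\nu$. Let $\gamma\in[-3,8]$ be such that $\nu=k+\gamma\ge1/4$. Then $\nu\asymp k$. Multiplying $\pi_k$ by $\theta^\gamma$ only shifts its index, so for any nonnegative function $X$ of $\theta$,
\begin{equation}\label{eq:tilt}
\E_k[\hat\theta^\gamma X]=\E_k[\hat\theta^\gamma]\;\E_\nu[X].
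\end{equation}
By parts (a) and (c) of Lemma \ref{lem:H},
\begin{equation}\label{eq:thetamom}
\E_k[\hat\theta^\gamma]=\frac{\Gamma(k)}{\Gamma(\nu)}\prod_{i=1,2}L_i^\gamma\,\frac{H_\nu(p_i)}{H_k(p_i)}\asymp\prod_{i=1,2}\Big(\frac{1+u_i}{1+u_i\omega_i}\Big)^\gamma\le\Omega^{-8}.
\end{equation}

Next, $\E_\nu[\theta]=R_\nu(p_1)R_\nu(p_2)/\nu$. By Lemma \ref{lem:H}(b), $0\le1-R_\nu(p_i)/\sqrt\nu\le1/(2\nu)+p_i/\sqrt\nu$. Since $\tau\le\min(1,2(1-\theta))$, we obtain
\begin{equation}\label{eq:taumom}
\E_\nu[\tau]\le C(\delta+1/k).
\end{equation}

For the negative moments of $\tau$, put $Y=\theta/(1-\theta)$, $p=p_1+p_2$ and $\partial=\partial_{p_1}+\partial_{p_2}$. Direct calculation gives $\partial M_\theta=-pYM_\theta$ and $\partial^2M_\theta=(p^2Y^2-2Y)M_\theta$. Differentiate the identity in Lemma \ref{lem:H}(a) once and twice. This is allowed because $p_1,p_2>0$, so that $M_\theta$ decays faster than any power of $1-\theta$. Using $H_\nu'=-H_{\nu+1}$, $R_\nu\le\sqrt\nu$ and $R_\nu R_{\nu+1}\le\nu$, we find
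\[
p\,\E_\nu[Y]\le2\sqrt\nu,\qquad p^2\,\E_\nu[Y^2]-2\,\E_\nu[Y]\le4\nu .
\]
Now $p\ge\sqrt k\,\Omega\delta$ and $1/\tau\le1+Y$. Hence $\E_\nu[\tau^{-1}]\le C(\Omega\delta)^{-1}$ and $\E_\nu[\tau^{-2}]\le C(\Omega\delta)^{-3}$. Together with \eqref{eq:taumom}, these bounds give
\begin{equation}\label{eq:Ups}
\E_\nu[\Upsilon]\le C\Omega^{-1}\big(\delta^{-1/2}+k^{-1/2}\delta^{-1}\big),\qquad\E_\nu[\Upsilon^2]\le C\Omega^{-3}\delta^{-2}.
\end{equation}

\medskip\noindent
{\bf Step 3. Average over the directions.}
We claim that each negative moment of $\omega_i$ is bounded uniformly in $k$ and $u_i$. For bounded $k$, this follows from $\omega_i\ge k^{-1/2}$. For large $k$, write
\[
\omega_i^{-1}=\frac{\|L_i\bm\xi_i\|/\sqrt k}{\langle\ones,L_i\bm\xi_i\rangle/k}.
\]
By \eqref{eq:excess}, the numerator has bounded moments. The denominator is $1/k$ times a sum of at least $k-1$ independent positive variables with bounded densities. It is therefore smaller than $\varepsilon$ with probability at most $(C\varepsilon)^{k-1}$. The claim follows from the Cauchy-Schwarz inequality.

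\medskip\noindent
{\bf Step 4. Conclusion.}
We have $T^4\le CZ^4(1+\hat\theta^4)$. So \eqref{eq:Wbound} bounds $W_k^\#$ by $CZ^5\Omega^{-1}$ times a sum of four terms $\hat\theta^\gamma\Upsilon$, with $\gamma\in[-3/2,4]$. For $k\ge2$ each of these exponents is allowed in Step 2. Then \eqref{eq:tilt}, \eqref{eq:thetamom}, \eqref{eq:Ups} and Step 3 give \eqref{eq:first}. After squaring, the exponents lie in $[-3,8]$. They are allowed for $k\ge4$, which gives \eqref{eq:second}. For $W_1^\ts$ we use the refined bound from Step 1, whose exponents lie in $[-3/4,4]$.\qed

\appendix

\section{Proof of Proposition \ref{prop:KR}}\label{app:KR}

\noindent{\bf Pivots and breakpoints.}
Almost surely, all square submatrices of $\bA$ are invertible. Given $\bA$ and a basis, the vector of basic variables is an invertible linear image of $(\bb+t\ones,\bc+t\ones)$. As $t$ varies, it traces a line with a fixed direction through a point that has a density. Almost surely, therefore, no basic variable vanishes identically, and no two vanish at the same $t$.

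The set of $t>0$ at which a given basis is optimal is an interval. By the previous paragraph, it is either empty or has nonempty interior. All basic variables are positive in its interior, and the breakpoints of the basis are its endpoints in $(0,\infty)$. At an interior point, strict complementary slackness shows that no other basis is optimal.

Primal and dual feasibility are preserved when $t$ increases. Hence these intervals tile the half-line of values $t>0$ for which the perturbed program has an optimum. The unbounded interval belongs to the empty basis. At the lower end of an interval, the self-dual method either certifies infeasibility for all smaller $t$, or pivots to a different basis that is optimal there. That basis owns the next interval.

So $N$ is the number of bases of positive size whose interval is nonempty. Each of them has two breakpoints, except that the last one may have only one. The total number of breakpoints is thus $2N$ or $2N-1$.

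A breakpoint of size one and type $\tx$ has $\bx=\bm0$, and must occur at $t=-\min_ib_i$. There are at most two of these, and at most two of the dual kind. All other breakpoints are counted in $P(m,n)+P(n,m)$. This proves the first claim.

\medskip\noindent{\bf The integral formulas.}
For type $\ts$, exchangeability reduces the count to $I=J=[k]$ and $s_{k+1}=0$, at the price of the factor $(m-k)\binom mk\binom nk$. Given $\bA$, the defining equations are
\[
\bb_{[k+1]}=\bA_{[k+1],[k]}\,\bx-t\ones,\qquad\bc_{[k]}=-\bB^\sT\by-t\ones .
\]
They give a linear map $(\bx,t,\by)\mapsto(\bb_{[k+1]},\bc_{[k]})$. This map is block triangular, with Jacobian $|D^\ts D|$, which is almost surely nonzero.

Condition on $\bA_{[k+1],[k]}$, $\bb_{[k+1]}$ and $\bc_{[k]}$, which determine $(\bx,\by,t)$. The remaining slacks and reduced costs are then independent, with laws $\cN(t,1+\|\bx\|^2)$ and $\cN(t,1+\|\by\|^2)$. They are all nonnegative with probability $\Phi(u_1)^{m-k-1}\Phi(u_2)^{n-k}$.

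Write $\varphi$ also for the standard Gaussian density of a vector. After changing variables and applying Tonelli's theorem, the probability of this breakpoint is
\[
\int\E\Big[|DD^\ts|\ \varphi\big(\bA_{[k+1],[k]}\bx-t\ones\big)\,\varphi\big(\bB^\sT\by+t\ones\big)\Big]\,\Phi(u_1)^{m-k-1}\Phi(u_2)^{n-k}\,\de\bx\,\de\by\,\de t .
\]
By Bayes' formula, the inner expectation is $\E_{\bx,\by,t}|DD^\ts|$ times the density of the equations. That density is $f(\bx,\by,t)\,\ba_1\varphi(u_1)$, because the equation $s_{k+1}=0$ is independent of \eqref{eq:basis}.

For type $\tx$, reduce to $x_k=0$, at the price of the factor $k\binom mk\binom nk$. The map $(x_1,\dots,x_{k-1},t,\by)\mapsto(\bb_{[k]},\bc_{[k]})$ has Jacobian $|D^\tx D|$, and the rest of the argument is the same.\qed

\section{Proof of Lemma \ref{lem:H}}\label{app:H}

Integrating the derivative of $r^\nu e^{-r^2/2-pr}$ over $(0,\infty)$ gives
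\begin{equation}\label{eq:rec}
H_{\nu+2}(p)+pH_{\nu+1}(p)=\nu H_\nu(p),\qquad p\in\R .
\end{equation}

(a) Consider the Ornstein-Uhlenbeck process with generator $\mathcal L g=g''-pg'$. Its transition density from $p$ to $p'$ at time $-\log\theta$, relative to $\cN(0,1)$, is $M_\theta(p,-p')$. So $\int_0^1\theta^{\nu-1}M_\theta(p,-p')\,\de\theta$ is its Green function with parameter $\nu$.

We use the standard form of the Green function of a one-dimensional diffusion with natural boundaries \cite[Chapter II.1]{BS02}. For $p\ge p'$, it is a constant multiple of $g_\downarrow(p)\,g_\uparrow(p')$. Here $g_\downarrow$ and $g_\uparrow$ are the positive decreasing and increasing solutions of $\mathcal Lg=\nu g$, which are unique up to constant factors. By \eqref{eq:rec} and $H_\nu'=-H_{\nu+1}$, we may take $g_\downarrow(p)=H_\nu(p)$ and $g_\uparrow(p)=H_\nu(-p)$.

Setting $p=p_1$ and $p'=-p_2$ proves (a) up to a factor that depends only on $\nu$. To identify this factor, take $p_1=p_2=0$ and use polar coordinates:
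\[
H_\nu(0)^2=\Gamma(\nu)\int_0^{\pi/2}(\sin2\vartheta)^{\nu-1}\,\de\vartheta=\Gamma(\nu)\int_0^1\frac{\theta^{\nu-1}}{\sqrt{1-\theta^2}}\,\de\theta .
\]

(b) Dividing \eqref{eq:rec} by $H_\nu$ gives $R_\nu(R_{\nu+1}+p)=\nu$. By H\"older's inequality, $\nu\mapsto\log H_\nu(p)$ is convex, so $R_\nu$ is nondecreasing in $\nu$. Applying the identity at $\nu$, and at $\nu-1$ when $\nu>1$, gives $\nu-1\le R_\nu(R_\nu+p)\le\nu$. The upper bound on $R_\nu$ follows. Inserting $R_{\nu+1}\le\sqrt{\nu+1}$ into the identity gives the lower bound.

(c) Let $Q=k/(\sqrt k+p)$. By (b), $R_\nu\asymp Q$ whenever $\nu\ge1/4$ and $|\nu-k|\le10$. Write $\gamma=j+\gamma'$, with $j$ an integer and $\gamma'\in[0,1)$. Telescoping gives $H_{k+\gamma}/H_{k+1+\gamma'}\asymp Q^{j-1}$ and $H_{k+1}/H_k\asymp Q$. Convexity of $\log H_\nu$ gives
\[
R_k^{\gamma'}\le H_{k+1+\gamma'}/H_{k+1}\le R_{k+1}^{\gamma'} .
\]
Multiplying the three estimates proves the claim.\qed

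\end{document}
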